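# Deterministic Fully Dynamic Maximum Flow and Bipartite Matching in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The size of a maximum matching can be maintained under edge insertions and deletions in subquadratic time, but the algorithms that do so rely on randomized polynomial identity testing. No deterministic algorithm was known to be polynomially faster than searching for an augmenting path from scratch. This was true even for the size of a bipartite matching, and even with amortization.

We give a deterministic algorithm with $O(n^{1.935})$ worst-case update time. It maintains the edges of an exact maximum bipartite matching. More generally, it maintains an exact maximum flow and a minimum cut in a directed graph whose integer capacities change by one unit per update.

Both results follow from a deterministic path reporting data structure for directed graphs that supports a new kind of update: reversing an entire path, of any length.

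## 1 Introduction

In the fully dynamic matching problem, an $n$-vertex graph undergoes edge insertions and deletions, and we must maintain a maximum matching. A constant number of augmenting path searches repair the matching after an update, which takes $O(n^2)$ time. The same holds for maximum flow under unit changes of capacities. Any polynomial improvement with truly subcubic preprocessing gives a truly subcubic algorithm for Boolean matrix multiplication [AW14], so algebraic methods appear unavoidable.

Sankowski [San07] beat the quadratic bound by maintaining the rank of a random evaluation of the Tutte matrix. This approach has two limitations. It is Monte Carlo, and it returns only the size of the matching.

For reachability and distances, both limitations have been removed. Paths can be reported against an adaptive adversary, by work of Karczmarz, Mukherjee and Sankowski [KMS22] and of Alokhina and van den Brand [AB24]. Van den Brand and Karczmarz [BK23] then gave a deterministic algorithm with $O(n^{1.969})$ update and query time.

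These data structures can find an augmenting path, but they cannot *apply* it. One augmentation may reverse $\Theta(n)$ edges of the residual graph, and they pay superlinear time for each edge. Maintaining the matching itself is posed as an open problem in [AB24] and again in [BKZ26].

We show that a whole path can be reversed in subquadratic time, deterministically. This removes both limitations for bipartite matching and for maximum flow.

### 1.1 Our Results and Comparison to Previous Work

| Reference | Problem | Update time | Output | Deterministic |
|---|---|---|---|---|
| augmenting paths | flow, matching | $O(n^2)$ | full solution | yes |
| [San07] | matching | $O(n^{1.495})$ | size | no |
| [BNS19] | matching | $O(n^{1.407})$ | size | no |
| [BKZ26] | matching | $\tilde O(n^{1.405})$ | matched vertices | no |
| [BKZ26] | bipartite matching of size $\mu$ | $O(\mu^2)$ | full solution | yes |
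| Theorem 1.1 | flow, bipartite matching | $O(n^{1.935})$ | full solution | yes |

**Flows and matchings.** Our main result is the following.

**Theorem 1.1.** *There are deterministic algorithms with $O(n^{2.503})$ preprocessing time and $O(n^{1.935})$ worst-case update time that explicitly maintain:*

1. *an integral maximum $st$-flow and a minimum $st$-cut in a directed graph with polynomially bounded integer capacities, where an update raises or lowers the capacity of one vertex pair by $1$;*
2. *a maximum matching and a minimum vertex cover in a bipartite graph under edge insertions and deletions.*

The flow value is not restricted. The exponents use the matrix multiplication bound $2.372$ of [DWZ23]. With the bound $9/4$ from the recent preprint [OAI26], the update time becomes $O(n^{1.917})$. Section 4.1 gives the general formula.

**Path reporting under path reversals.** Theorem 1.1 uses the following data structure as a black box.

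**Theorem 1.2.** *There is a deterministic data structure for directed multigraphs with $O(n^{2.503})$ preprocessing time that supports each of these operations in $O(n^{1.935})$ worst-case time:*

- *Insert$(u,v)$ and Delete$(u,v)$ add or remove one edge.*
- *Reverse$(P)$ reverses every edge of a given simple directed path $P$.*
- *Query$(s,t)$ returns all vertices reachable from $s$, and a simple $st$-path if there is one.*

We call the first three operations *updates*. A reversal can change the adjacency matrix by rank $\Theta(n)$, so dynamic matrix inverse does not handle it efficiently.

**Ideas from earlier work.** Several ingredients have known origins.

- Counting paths for dynamic reachability is due to King and Sagert [KS02]. We correct the counts after a batch of failures in the manner of [BS19].
- Kogan and Parter [KP22] use minimum-cost flow to find a few paths that leave only short paths uncovered. Lemma 3.4 extends this idea from paths to flows.
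- Setting aside congested vertices is due to Probst Gutenberg and Wulff-Nilsen [PW20], and [BK23] combine it with path counting. Lemma 3.6 is a fractional version that needs few matrix products.
- Turning a spanning tree with few cut edges into an order with few intervals appears in [CW89, DP10].

The new part is a graph search whose reached set remains a union of few intervals in one fixed order, however long the reversed paths are.

**Other related work and open problems.** With only insertions or only deletions, thresholded and approximate flow problems can be solved in almost-linear total time [CKL+24, BCK+24]. Flow oracles for a small number of edge changes are studied in [ACP+25, CKS26]. See [BKP26] for recent work on dynamic distances. We make no claim that Theorem 1.2 is the fastest deterministic structure when there are no reversals.

Our method does not cover non-bipartite matching or flows with costs. It also leaves a wide gap to the randomized bounds for the matching size.

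### 1.2 Organization

Section 1.3 fixes notation and Section 2 outlines the algorithm. Section 3 constructs an oracle that answers a query after a bounded number of updates. Section 4 derives Theorems 1.1 and 1.2 from it. Two routine constructions are deferred to Appendix A.

### 1.3 Preliminaries

**Graph notation.** Graphs are directed multigraphs without loops on a fixed set $V$ of $n$ vertices. We write $G(u,v)\le n^{O(1)}$ for the number of edges from $u$ to $v$. The notation $\tilde O$ hides factors polylogarithmic in $n$.

For $x\in\mathbb R_{\ge0}^{V\times V}$, define
$$\operatorname{div}x(v)=\sum_u \big(x(v,u)-x(u,v)\big),\qquad \operatorname{ex}(x)=\tfrac12\|\operatorname{div}x\|_1 .$$
For $Z\subseteq V$, let $\bar Z=V\setminus Z$, and let $x(Z,\bar Z)$ be the sum of $x$ over $Z\times\bar Z$. Summing the divergence over $Z$ gives
$$|x(Z,\bar Z)-x(\bar Z,Z)|\le \operatorname{ex}(x). \tag{1}$$

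**Static tools.** Fix a constant $2<\omega\le2.6$ such that rational $n\times n$ matrices can be multiplied by a bilinear algorithm with $O(n^\omega)$ operations. We may take $\omega=2.372$ [DWZ23]. For $b\le n$, an $n\times b$ matrix and a $b\times b$ matrix with $\ell$-bit integer entries can then be multiplied in $\tilde O(\ell nb^{\omega-1})$ time.

We also use the following result of [BCK+23]. In a network with $m$ arcs and polynomially bounded integer capacities and costs, an integral minimum-cost circulation can be computed deterministically in $m^{1+o(1)}$ time.

**Flipped edges.** We treat parallel edges as distinct objects and let an update act on an arbitrary copy. Suppose some updates turn a graph $D$ into $G$. Each edge of $D$ is then unchanged, deleted, or *flipped*, meaning that it is present in $G$ with the opposite direction. Let $R(u,v)$ be the number of flipped edges that went from $u$ to $v$ in $D$.

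**Lemma 1.3.** *After $k$ updates, $0\le R\le D$ and $\operatorname{ex}(R)\le k$.*

*Proof.* Let $\hat R$ count all edges that have been reversed an odd number of times, including inserted and deleted ones, each in its initial direction. Reversing an edge that currently points from $u$ to $v$ adds $\mathbf 1_u-\mathbf 1_v$ to $\operatorname{div}\hat R$. Along a path these terms telescope, so each Reverse raises $\operatorname{ex}(\hat R)$ by at most $1$. We obtain $R$ from $\hat R$ by dropping the inserted and deleted edges, and each dropped edge raises $\operatorname{ex}$ by at most $1$. ∎

## 2 Technical Outline

We preprocess a snapshot $D$ of the graph and use it for $K$ updates. The aim is to save a small polynomial factor $h$ over ordinary graph search.

### 2.1 Warm-up: Graphs Covered by Long Paths

Suppose $V$ can be partitioned into $n/h$ paths of $D$, and number the vertices along these paths. In the current graph, call an edge cheap if it lies on one of the paths, was inserted, or is flipped. There are $O(nK)$ cheap edges, and our search always follows them first.

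Consider the reached set $Z$ at a moment when no cheap edge leaves it. A flipped edge that entered $Z$ in $D$ would now leave $Z$, so $R(\bar Z,Z)=0$. By (1), $R(Z,\bar Z)\le K$. Every original path edge leaving $Z$ has been flipped or deleted, so there are at most $2K$ of them.

Hence $\bar Z$ is a union of $O(n/h+K)$ intervals, even if the reversals have touched every vertex. With precomputed successor pointers, we list the unreached neighbors of a vertex in constant time per interval and per neighbor. The whole search takes $\tilde O(n^2/h+nK)$ time.

### 2.2 General Graphs

In general we remove long walks for as long as possible. After contracting strongly connected components, the remainder is an acyclic graph of depth less than $h$. Its path counts have $\tilde O(h)$ bits, so we can compute them exactly, and no randomization is needed. The search uses these counts to jump across the remainder. Three problems arise.

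**Reversed paths cross the remainder.** They might invalidate $\Theta(n)$ of its vertices. We prevent this by computing a flow of value about $n/h$, with enlarged capacities, that covers as much of the remainder as possible. The covered vertices can be ordered into few intervals as in the warm-up. Optimality of the flow implies that any $K$ updates damage only $O(Kh)$ of the other components. Deleting those is a low-rank correction to the counts.

**The correction is too expensive to apply to every lookup.** Corrected counts are nonnegative. So we test only their sums over prefixes of the unreached set, and find new vertices by binary search. This needs $\tilde O(n)$ corrections in total.

**The counts are long.** Reading $n^2/h$ numbers of $\tilde O(h)$ bits takes quadratic time. We therefore read a number only if a precomputed one-word test shows that it is nonzero. A read is wasted when the updates have destroyed all the paths it counts. After setting aside a few congested components, this happens only $\tilde O(n^2/h^2)$ times.

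## 3 Path Reporting After a Batch of Updates

This section proves the following theorem.

**Theorem 3.1.** *Let $h\ge2$ and $K\ge1$ be integers with $Kh^6\le n$. A graph $D$ can be preprocessed in $\tilde O(n^\omega h^2)$ time so that, given at most $K$ updates that turn $D$ into $G$, any Query$(s,t)$ on $G$ can be answered in time*
$$\tilde O\big(n^2/h+nh(Kh)^{\omega-1}\big).$$
*Both algorithms are deterministic.*

Sections 3.1 and 3.2 describe the preprocessing, and Sections 3.3 and 3.4 describe the query. Throughout, we use the parameters
$$b=5Kh,\qquad \tau=\frac{n^2}{Kh^3},\qquad \rho=\text{the power of two in }\Big(\frac{n}{2Kh},\frac n{Kh}\Big].$$

### 3.1 Auxiliary Structures

A *chain* is an ordered set of between $h$ and $2h$ vertices in which every vertex reaches its successor within the subgraph of $D$ induced by the set.

**Lemma 3.2 (proof in Appendix A).** *In $O(n^2h)$ time we can find disjoint chains such that the set $U$ of remaining vertices has the following property. The strongly connected components of $D[U]$ visited by any walk in $D[U]$ have total size less than $h$.*

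We call the strongly connected components of $D[U]$ *clusters*. For $v\in U$, let $\operatorname{in}_x(v)$ be the sum of $x(u,v)$ over all $u$ outside the cluster of $v$. Define
$$\phi(x)=\sum_{v\in U}\min\{1,\operatorname{in}_x(v)\}.$$
Call $x\in\mathbb R^{V\times V}$ *feasible* if $0\le x\le\rho D$ and $\operatorname{ex}(x)\le\rho(K+1)$.

**Lemma 3.3 (proof in Appendix A).** *In $n^{2+o(1)}$ time we can find an integral feasible $x$ that maximizes $\phi$ over all feasible vectors and has at most $n^2/\rho+O(n\log n)$ nonzero entries.*

Fix this $x$. A cluster is *covered* if $x$ is positive on some pair with exactly one end in it, and *free* otherwise. We set $x$ to zero inside the free clusters. This preserves feasibility and $\phi(x)$.

Let $Y$ be the union of the chains and the covered clusters. Let $H\subseteq Y\times Y$ consist of the support of $x$ and all pairs that lie within one chain or one covered cluster. Then $|H|=\tilde O(nKh)$.

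The next two lemmas state what $x$ achieves. First, a small flow enters few free clusters.

**Lemma 3.4.** *Let $R$ be integral with $0\le R\le D$ and $\operatorname{ex}(R)\le K+1$. Then $R$ enters at most $2Kh$ free clusters.*

*Proof.* Suppose $R$ enters $r$ free clusters. Each contains a vertex $v$ with $\operatorname{in}_x(v)=0$ and $\operatorname{in}_R(v)\ge1$, so $\phi(x+R)\ge\phi(x)+r$.

The vector $\frac\rho{\rho+1}(x+R)$ is feasible. Also, $\phi(\lambda y)\ge\lambda\phi(y)$ for $0\le\lambda\le1$. By optimality of $x$,
$$\phi(x)\ge\frac{\rho}{\rho+1}\big(\phi(x)+r\big).$$
Thus $r\le\phi(x)/\rho\le n/\rho\le2Kh$. ∎

Second, a small cut splits $Y$ into few intervals.

**Lemma 3.5.** *In $O(n^2)$ time we can order $Y$ so that the following holds for every $Z\subseteq V$. If at most $2K$ edges of $D$ leave $Z$ along pairs in $H$, then $Y\setminus Z$ is a union of $O(n/h)$ intervals.*

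*Proof.* Order each covered cluster arbitrarily. Let $T$ be the undirected graph on $Y$ formed by the support of $x$ and by the consecutive pairs in each chain and each covered cluster. Take a spanning forest of $T$ and list its trees one after another, each in preorder.

The tree paths between consecutive vertices use each forest edge at most twice. So it suffices to show that $T$ has $O(n/h)$ components and $O(n/h)$ edges between $Z$ and $\bar Z$.

*Components.* Suppose a component of $T$ contains no chain and no vertex with $\operatorname{div}x\ne0$. It then consists of covered clusters, and $x$ restricted to it is a circulation that is positive on a pair joining two clusters. That pair lies on a cycle of $D[U]$, which is impossible. So $T$ has at most $n/h+2\rho(K+1)=O(n/h)$ components.

*Cut edges.* Since $x\le\rho D$ is supported on $H$, we have $x(Z,\bar Z)\le2K\rho$. By (1), also $x(\bar Z,Z)=O(K\rho)$. As $x$ is integral, its support contributes $O(K\rho)=O(n/h)$ cut edges.

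At most $2K$ chains and covered clusters contain an edge of $D$ that leaves $Z$. Together they contribute $O(Kh)=O(n/h)$ cut edges. In every other chain, $Z$ is a suffix, which gives at most one cut edge. Every other covered cluster lies entirely inside or outside $Z$. ∎

### 3.2 Counting Paths Through Free Clusters

We define a simple acyclic graph $\mathcal D$ with at most $3n$ nodes. Its nodes are the free clusters, together with a source $v^-$ and a sink $v^+$ for each $v\in V$. For free clusters $Q\neq Q'$ and $v\notin Q$, it has the arc

- $Q\to Q'$ if $D$ has an edge from $Q$ to $Q'$;
- $v^-\to Q$ if $D$ has an edge from $v$ to $Q$;
- $Q\to v^+$ if $D$ has an edge from $Q$ to $v$.

For a set $S$ of free clusters, let $V(S)$ be their union. Let $N_S(p,q)$ be the number of paths from $p$ to $q$ in $\mathcal D$ that contain no node of $S$, where paths with no arcs are allowed.

By Lemma 3.2, the clusters on a path have total size less than $h$. So paths have at most $h$ arcs, and $N_S(p,q)\le n^h$. Repeated squaring computes the matrix $N_S$ in $\tilde O(n^\omega h)$ time.

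**Lemma 3.6.** *In $\tilde O(n^\omega h^2)$ time we can find a set $C$ of free clusters with $|V(C)|=\tilde O(n/h)$ such that the following holds. For every set $F$ of free clusters, at most $2\tau|F|$ pairs $(p,q)$ satisfy both $N_C(p,q)>0$ and $N_F(p,q)=0$.*

*Proof.* Start with $C=\emptyset$, and call every pair with $N_\emptyset(p,q)>0$ *pending*. Repeat the following round until no pair is pending.

1. Each pending pair puts weight $w(p,q)=2^{-\lfloor\log_2N_C(p,q)\rfloor}$ on each of its paths that avoid $C$. Its total weight lies in $[1,2)$.
2. The *load* of a cluster is the total weight of the paths through it, including the weights of pairs settled in earlier rounds. Add to $C$ every cluster with load greater than $\tau$.
3. A pending pair becomes *settled* if at least half of its weighted paths avoid the new $C$. It keeps its weights on those paths for good. All other weights from step 1 are erased. A pair with $N_C(p,q)=0$ stops being pending.

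*Size of $C$.* A pair stays pending only if its count is more than halved, so there are $O(h\log n)$ rounds. The total weight is at most $18n^2$, and hence $\sum_Q|Q|\cdot\operatorname{load}(Q)\le18n^2h$. Each round therefore adds at most $18n^2h/\tau=18Kh^4$ vertices to $V(C)$. The total is $O(Kh^5\log n)=\tilde O(n/h)$.

*Correctness.* We claim that after each round, settled pairs put load at most $\tau$ on every cluster. A cluster in $C$ receives nothing from the newly settled pairs, so the claim follows by induction. A cluster outside $C$ had load at most $\tau$ in step 2, and step 3 only erases weight.

At the end, every pair with $N_C(p,q)>0$ is settled and has total weight at least $1/2$. If $N_F(p,q)=0$, all of this weight is on paths that meet $F$. Those paths carry weight at most $\tau|F|$ in total, which gives the bound.

*Complexity.* Set $w=0$ on pairs that are not pending. The load that pending pairs put on $Q$ is
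$$\sum_{p,q}N_C(p,Q)\,w(p,q)\,N_C(Q,q)=(N_C^\top wN_C^\top)(Q,Q).$$
The load of the newly settled pairs is computed in the same way with the new $C$, and is added to a running total. All numbers are dyadic rationals with $\tilde O(h)$ bits, so a round takes $\tilde O(n^\omega h)$ time. ∎

From now on, write $N=N_C$. Removing a few more clusters is a low-rank change to this matrix.

**Lemma 3.7.** *Given $N$ and a set $F$ of at most $b$ free clusters, in $\tilde O(nhb^{\omega-1})$ time we can compute vectors $a_p,r_p\in\mathbb Z^b$ with $\tilde O(h)$-bit entries, for all nodes $p$, such that*
$$N_{C\cup F}(p,q)=N(p,q)-\langle a_p,r_q\rangle.$$

*Proof.* Let $J=F\setminus C$. For $Q\in J$, let $M(p,Q)$ count the paths from $p$ to $Q$ that avoid $C$ and meet $J$ only in their last node. Splitting a path at its first node in $J$ gives
$$N-N_{C\cup F}=M\cdot N[J,\cdot]\qquad\text{and}\qquad N[\cdot,J]=M\cdot N[J,J].$$
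So we take $a_p=M[p,\cdot]$ and $r_q=N[J,q]$, padded with zeros.

To compute $M$, write $N[J,J]=I+B$. The entries of $B^i$ count paths with $i-1$ marked inner nodes. Thus they are at most $(2n)^h$, and $B^h=0$. We obtain $(I+B)^{-1}=(I-B)(I+B^2)(I+B^4)\cdots$ with $O(\log h)$ products. One more product gives $M=N[\cdot,J](I+B)^{-1}$. ∎

**Numbering and tables.** We identify $V$ with $\{1,\dots,n\}$ as follows. First comes $V(C)$, cluster by cluster, in *reverse* topological order of $\mathcal D$. Next comes $Y$, in the order of Lemma 3.5. The other vertices come last.

For all $u$ and $i$, we store the smallest $v\ge i$ with $D(u,v)>0$. For every row $(N(u^-,v^+))_{v\in V}$ and every column $(N(u^-,Q))_{u\in V}$, we store the prefix sums and the prefix counts of nonzero entries. We can then test in $O(1)$ time whether an interval of a row or column contains a nonzero entry, and compute its sum in $\tilde O(h)$ time.

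This completes the preprocessing. Its total time is $\tilde O(n^\omega h^2)$.

### 3.3 Searching the Updated Graph

We are now given at most $K$ updates and vertices $s,t$. Replaying the updates takes $\tilde O(nK)$ time. It yields $R$ and lets us look up any $G(u,v)$ in $\tilde O(1)$ time.

Let $F$ be the set of free clusters that satisfy at least one of these conditions:

1. The cluster contains $s$, $t$, or an endpoint of an inserted or deleted edge.
2. It contains a vertex with $\operatorname{div}R\ne0$.
3. It contains exactly one end of a flipped edge.

**Lemma 3.8.** *We have $|F|\le b$. For every free cluster $Q\notin F$, the graph $G[Q]$ is strongly connected, and the edges with exactly one end in $Q$ are the same in $D$ and $G$.*

*Proof.* Condition 1 holds for at most $2K+2$ clusters. Condition 2 holds for at most $2K$, by Lemma 1.3. If a cluster satisfies condition 3 but not condition 2, then $R$ enters it, and Lemma 3.4 allows at most $2Kh$ such clusters. The sum is at most $5Kh$.

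For $Q\notin F$, the claim about the boundary edges is immediate. Inside $Q$, the flipped edges form a circulation. Reversing a circulation preserves the number of edges crossing every cut in each direction, so $G[Q]$ is strongly connected. ∎

Consequently, every path in $\mathcal D$ that avoids $F$ *lifts* to a walk in $G$ through the same clusters. Here we read $u^-$ and $v^+$ as $u$ and $v$.

Write $N'=N_{C\cup F}$ and compute the vectors of Lemma 3.7. Call a pair $(p,q)$ *bad* if $N(p,q)>0$ and $N_F(p,q)=0$. By Lemma 3.6,
$$\text{the number of bad pairs is at most }2\tau b=10n^2/h^2. \tag{2}$$

Let $X=Y\cup V(C)\cup V(F)$, and call the free clusters outside $C\cup F$ *hidden*. Note that $s,t\in X$. For $u,v\in X$, we say that $(u,v)$ is a *link* if $G(u,v)>0$ or $N'(u^-,v^+)>0$.

Every link lifts to a walk in $G$. Conversely, by Lemma 3.8, any two consecutive vertices of $X$ on a path of $G$ form a link. So reachability between vertices of $X$ is the same in $G$ and in the graph of links.

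A pair $(u,v)\in X\times X$ with $G(u,v)>0$ is *cheap* if it belongs to $H$, or if one of its current edges is inserted or flipped. We can list all cheap pairs in $\tilde O(nKh)$ time.

**Lemma 3.9.** *If no cheap pair leaves $Z\subseteq X$, then $X\setminus Z$ and $Z$ are unions of $\tilde O(n/h)$ intervals.*

*Proof.* By Lemma 3.8, a flipped edge with one end in $X$ has both ends in $X$. If it entered $Z$ in $D$, it would now give a cheap pair leaving $Z$. Thus $R(\bar Z,Z)=0$, and (1) gives $R(Z,\bar Z)\le K$.

Every edge of $D$ that leaves $Z$ along a pair in $H$ is flipped or deleted. So there are at most $2K$ such edges, and Lemma 3.5 applies. Finally, $X\setminus Y$ has only $\tilde O(n/h)+bh=\tilde O(n/h)$ vertices. ∎

**Algorithm 1 (search from $s$).** To *close* $Z$ means to add all vertices reachable from it by cheap pairs, recording their parents.

1. Set $Z=\{s\}$ and close $Z$.
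2. While $Z$ contains an unscanned vertex, choose one, $u$, from $V(C)$ if possible. Then do the following:
   - *Scan* $u$: find all $v\in X\setminus Z$ such that $(u,v)$ is a link.
   - Add these vertices to $Z$ with parent $u$, and close $Z$.

At termination, $Z$ is the set of vertices of $X$ that are reachable from $s$.

**Lemma 3.10.** *Algorithm 1 can be implemented in $\tilde O(n^2/h)$ time.*

*Proof.* We keep the maximal intervals of $X\setminus Z$ in a search tree. We also keep the vectors $r_{v^+}$ for $v\in X\setminus Z$ in a balanced tree of partial sums. Removing a vertex or obtaining a prefix sum takes $\tilde O(bh)$ time.

Closing $Z$ examines each cheap pair once over the whole search. By Lemma 3.9, there are $\tilde O(n/h)$ intervals during each scan. Visiting every interval in every scan therefore costs $\tilde O(n^2/h)$.

*Links that are edges.* No cheap pair leaves $Z$, so every edge of $G$ from $u$ to $X\setminus Z$ is an unchanged edge of $D$. In each interval we list the vertices $v$ with $D(u,v)>0$, and keep those with $G(u,v)>0$. Over all scans, at most $n$ listed pairs are kept and at most $nK$ are discarded.

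*Links through hidden clusters.* Consider the function
$$\sigma(i)=\sum_{v\in X\setminus Z,\ v\le i}N'(u^-,v^+)=\sum_{v\in X\setminus Z,\ v\le i}N(u^-,v^+)-\Big\langle a_{u^-},\sum_{v\in X\setminus Z,\ v\le i}r_{v^+}\Big\rangle .$$
It is nondecreasing, and it jumps exactly at the vertices we want.

Call an interval *active* if it contains some $v$ with $N(u^-,v^+)>0$. At the start of the scan, we compute the sum of $N(u^-,v^+)$ over each active interval, together with the running totals. This costs $\tilde O(h)$ per active interval.

After that, any value $\sigma(i)$ costs $\tilde O(bh)$. Binary search finds $j$ jumps with $O((j+1)\log n)$ evaluations. Each vertex is found once, so all evaluations together cost $\tilde O(nbh)\le\tilde O(n^2/h)$.

*Number of active intervals.* It remains to show that there are $\tilde O(n^2/h^2)$ active intervals over all scans. The scans of vertices in $V(C)$ contribute $|V(C)|\cdot\tilde O(n/h)=\tilde O(n^2/h^2)$.

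Now let $u\notin V(C)$. In each active interval, pick one $v$ with $N(u^-,v^+)>0$. Each vertex is scanned once, so by (2) only $O(n^2/h^2)$ picks give a bad pair $(u^-,v^+)$.

For any other pick, $\mathcal D$ has a path from $u^-$ to $v^+$ that avoids $F$. Lifting it gives a sequence of links from $u$ to $v$ whose inner vertices all lie in $V(C)$. The algorithm scans every reached vertex of $V(C)$ before it scans another vertex outside $V(C)$. By induction along the sequence, $v$ has joined $Z$ by then. So each $v$ is picked in this way at most once, which adds at most $n\le n^2/h^2$ intervals. ∎

### 3.4 Reconstructing the Path and the Reachable Set

The next proof uses a no-shortcut argument in the spirit of [AB24].

**Lemma 3.11.** *If $t\in Z$, we can find a simple $st$-path in $G$ in $\tilde O(nhb^{\omega-1})$ time.*

*Proof.* The parent pointers give a simple path of links from $s$ to $t$. Call a link $(u,v)$ on it *virtual* if $G(u,v)=0$. For each virtual link, consider an arbitrary path from $u^-$ to $v^+$ through hidden clusters.

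These paths share no cluster. Suppose the paths of $(u,v)$ and of a later virtual link $(u',v')$ did share one. Then $N'(u^-,v'^+)>0$, so $v'$ would be in $Z$ right after the scan of $u$. But $v'$ joined $Z$ in the later scan of $u'$.

The paths therefore lift to a simple $st$-path $P$ in $G$. Imagine applying Reverse$(P)$ as one more update. The resulting matrix $R$ would enter every hidden cluster on $P$. By Lemmas 1.3 and 3.4, $P$ visits at most $2Kh$ hidden clusters. In particular, there are at most $2Kh\le b$ virtual links.

By Lemma 3.7, one product of an $O(n)\times b$ and a $b\times b$ matrix gives $N'(p,v^+)$ for all nodes $p$ and all heads $v$ of virtual links. To expand $(u,v)$, start at $u^-$ and repeatedly move to an out-neighbor $p$ with $N'(p,v^+)>0$. There are $O(b)$ moves in total, and each inspects $O(n)$ entries. Searching inside the visited clusters takes $O(nh)$ further time. ∎

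**Lemma 3.12.** *We can find all hidden clusters reachable from $s$ in $\tilde O(n^2/h)$ time.*

*Proof.* For the final set $Z$ and a hidden cluster $Q$, let
$$\sigma_Q(i)=\sum_{u\in Z,\ u\le i}N'(u^-,Q).$$
Then $Q$ is reachable if and only if $\sigma_Q(n)>0$. We compute the prefix sums of the vectors $a_{u^-}$ over $u\in Z$ once, in $\tilde O(nbh)$ time.

For each $Q$, go through the $\tilde O(n/h)$ intervals of $Z$ from left to right. Call an interval active if it contains some $u$ with $N(u^-,Q)>0$, and keep a running sum of $N(u^-,Q)$ over the active intervals. After active intervals number $1,2,4,\dots$, and after the last one, evaluate $\sigma_Q$ at the right end of that interval in $\tilde O(bh)$ time. Stop as soon as the value is positive.

We claim that if $u\in Z$ and $N_F(u^-,Q)>0$, then $\sigma_Q(u)>0$. Take a path from $u^-$ to $Q$ that avoids $F$. If it also avoids $C$, we are done. Otherwise, let $u'$ be the last vertex of $V(C)$ on its lift. Then $u'\in Z$ and $N'(u'^-,Q)>0$. Moreover $u'<u$, because $V(C)$ is numbered first and in reverse topological order. This proves the claim.

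Thus every active interval at whose right end $\sigma_Q$ is zero contains some $u$ for which $(u^-,Q)$ is bad. If $\beta_Q$ bad pairs end in $Q$, we process at most $2(\beta_Q+1)$ active intervals. By (2), the total time is
$$\tilde O\Big(n\cdot\frac nh+h\cdot\frac{n^2}{h^2}+nbh\Big)=\tilde O(n^2/h).\qquad∎$$

*Proof of Theorem 3.1.* The preprocessing bound was shown in Section 3.2. The vertices reachable from $s$ are those of $Z$ and those of the clusters found in Lemma 3.12. The path comes from Lemma 3.11. Adding the costs of Lemmas 3.7 and 3.10–3.12, with $b=5Kh$, gives the query bound. ∎

## 4 Applying the Oracle

### 4.1 Final Complexities

**Corollary 4.1.** *Let*
$$\delta=\min\Big\{\frac{3-\omega}{9},\ \frac{3\omega-\omega^2-1}{4\omega-2}\Big\}.$$
*The operations of Theorem 1.2 can be supported deterministically in $\tilde O(n^{2-\delta})$ worst-case time, after $\tilde O(n^{\omega+2\delta})$ preprocessing.*

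*Proof.* Take $h=\lfloor n^\delta\rfloor$ and $K=\lfloor n^{\omega-2}h^3\rfloor$. We may assume that $n$ is large enough that $h\ge2$. The first bound on $\delta$ gives $Kh^6\le n$. The second is equivalent to
$$1+\delta+(\omega-1)(\omega-2+4\delta)\le2-\delta .$$
So a query in Theorem 3.1 takes $\tilde O(n^{2-\delta})$ time.

Divide the updates into epochs of length $\lfloor K/2\rfloor$ and log them. During each epoch, a background process reconstructs the graph as it was at the start of that epoch, using the previous snapshot and the log. It then preprocesses this graph. Spread evenly over the epoch, this work costs $\tilde O(n^\omega h^2/K)=\tilde O(n^{2-\delta})$ per update.

Queries use the oracle for the start of the previous epoch, or the initial oracle during the first epoch. That oracle is at most $K$ updates old. ∎

For $\omega=2.372$ we get $0.0653<\delta<0.0654$, which proves Theorem 1.2.

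The matrix multiplication exponent is the same over $\mathbb Q$ and $\mathbb C$. So the bound of [OAI26] allows any $\omega>9/4$. Then $\delta$ approaches $1/12$, and the time per operation is $O(n^{1.917})$.

### 4.2 Flows and Matchings

*Proof of Theorem 1.1.* Let $c$ be the capacities. We maintain an integral maximum flow $f$, written so that $f(v,u)=-f(u,v)$. The initial flow is computed with [BCK+23]. We store the residual multigraph $G=c-f$ in the data structure of Theorem 1.2. Sending one unit of flow along a simple path $P$ corresponds to Reverse$(P)$.

*Raising $c(u,v)$.* The maximum value grows by at most $1$. Call Insert$(u,v)$, and send one unit along an $st$-path if there is one.

*Lowering $c(u,v)$.* If $G(u,v)>0$, call Delete$(u,v)$. The flow remains maximum. Otherwise $f(u,v)=c(u,v)\ge1$, and so $G(v,u)\ge1$. There are two cases.

- Suppose $u$ reaches $v$ in $G$. Send one unit along a $uv$-path and then along $(v,u)$. Then call Delete$(u,v)$. The value is unchanged, so the flow remains maximum.
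- Suppose the set $Z$ of vertices reachable from $u$ does not contain $v$. In a flow decomposition, $(u,v)$ then lies on no cycle, so it lies on an $st$-path. Hence $u$ reaches $s$ and $t$ reaches $v$ in $G$. It follows that $s\in Z$ and $t\notin Z$. No residual edge leaves $Z$, so $Z$ is a minimum cut crossed by $(u,v)$, and the maximum value drops by $1$. Find a $tv$-path, which avoids $Z$, and a $us$-path, which stays in $Z$. Join them with $(v,u)$, send one unit along the resulting simple path, and call Delete$(u,v)$.

After each update, the set reachable from $s$ is a minimum cut. An update uses $O(1)$ data structure operations and changes $O(n)$ entries of $f$. This proves part 1.

For part 2, let the two sides of the graph be $A$ and $B$. Apply part 1 to the usual unit-capacity network $s\to A\to B\to t$. The edges between $A$ and $B$ that carry flow form a maximum matching. If $Z$ is the set reachable from $s$, then $(A\setminus Z)\cup(B\cap Z)$ is a minimum vertex cover by König's construction. ∎

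## A Proofs for the Auxiliary Structures

*Proof of Lemma 3.2.* First run the path-based algorithm for strongly connected components [Gab00]. Its stack is a sequence of vertex sets. Each set induces a strongly connected subgraph, and there is an edge from each set to the next. Whenever the stack holds $h$ vertices, remove them from the graph as a chain and continue with an empty stack.

When a component is completed, all edges leaving it lead to removed vertices or to components completed earlier. So the completed components are exactly the strongly connected components of the remaining graph, and each has size less than $h$. This phase takes $O(n^2)$ time.

Next contract these components, and run a depth-first search over states $(Q,j)$ with $0\le j<h$. Here $j$ is the total size of the components before $Q$ on the current path. The search starts from each state $(Q,0)$ whose component has not been removed, and never enters a state twice. On entering $(Q,j)$, it does one of two things:

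- If $j+|Q|\ge h$, it removes the components on the current path and abandons that path. These components form a chain of size less than $2h$.
- Otherwise, it tries $(Q',j+|Q|)$ for each remaining successor $Q'$ of $Q$.

If the search backtracks from a state without success, no continuation from that state reaches total size $h$. Later removals cannot create one. So at the end no path of total size at least $h$ remains. There are at most $nh$ states, and each costs $O(n)$ time. ∎

*Proof of Lemma 3.3.* Build a network on $V$, a gate $v'$ for each $v\in U$, and two further nodes $z,z'$. It has the following arcs.

- Each pair $(u,v)$ with $D(u,v)>0$ gives a *main arc* of capacity $\rho D(u,v)$ and cost $1$. It goes from $u$ to $v'$ if $v\in U$ and $u$ is outside the cluster of $v$. Otherwise it goes from $u$ to $v$.
- Each gate $v'$ has two arcs to $v$. One has capacity $1$ and cost $-(n^2+1)$. The other is unbounded and has cost $0$.
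- There are unbounded arcs $z\to v$ and $v\to z'$ for all $v\in V$, and an arc $z'\to z$ of capacity $\rho(K+1)$. All of these have cost $0$.

Unbounded capacities can be replaced by $n^{O(1)}$. The restrictions of circulations to the main arcs are exactly the feasible vectors. The cheapest circulation that restricts to $x$ costs $\|x\|_1-(n^2+1)\phi(x)$.

*Optimality.* Apply the integrality theorem for circulations with the main arc costs set to zero. It shows that $\phi$ has an integral maximizer $y$. Decompose $y$ into simple cycles and $\operatorname{ex}(y)$ simple paths, each carrying one unit. For each $v$ with $\operatorname{in}_y(v)>0$, keep one path or cycle that enters $v$ from outside its cluster.

The result is an integral maximizer with $\ell_1$-norm at most $n^2$. Hence an integral minimum-cost circulation gives a maximizer $x$ of $\phi$ with $\|x\|_1\le n^2$. We compute one in $n^{2+o(1)}$ time.

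*Sparsity.* We round bit by bit, as in [Coh95]. For $j=0,\dots,\log_2\rho-1$, consider the unfrozen main arcs whose flow is an odd multiple of $2^j$. Ignoring directions, split them into edge-disjoint cycles and a forest, which takes $O(n^2)$ time. Freeze the arcs of the forest, of which there are fewer than $2n$. Push $2^j$ units around each cycle, in a direction that does not increase $\|x\|_1$.

The capacities of the main arcs are multiples of $2^{j+1}$, so the result is a circulation within the capacity bounds. No other arc changes, so $\phi$ is preserved. After step $j$, every unfrozen main arc carries a multiple of $2^{j+1}$.

At the end, $O(n\log n)$ arcs are frozen. All other main arcs carry multiples of $\rho$, so at most $n^2/\rho$ of them are nonzero. ∎
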